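\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\ep}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem*{mainteo}{Main Theorem}
\newtheorem*{anteo}{Analytic Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[teo]{Remark}

\title[Smooth minimal diffeomorphisms over any ergodic translation]{Smooth minimal diffeomorphisms on $\T^2$ over any ergodic translation, with one or uncountably many ergodic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ergodic translation of $\T^2$, Diophantine or not, is an almost one-to-one factor of a minimal $C^\infty$ diffeomorphism of $\T^2$ with uncountably many ergodic measures. This answers a question of Passeggi and Sambarino. The same method gives, in class $C^\infty$ and over every ergodic translation, a diffeomorphism with all the properties of their $C^{3-\ep}$ examples. Over some translations we also obtain minimal, non uniquely ergodic examples which are real analytic and preserve area.
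\end{abstract}
\maketitle

\section{Introduction.}

By Denjoy's theorem, a $C^2$ circle diffeomorphism with irrational rotation number is conjugate to a rotation. Even without differentiability, such a map has only one invariant measure. This paper is about the failure of both facts on $\T^2=\R^2/\Z^2$. Let $\alpha\in\R^2$ be \textit{totally irrational}, that is, such that the translation $R_\alpha(z)=z+\alpha$ is ergodic. A diffeomorphism $f$ is \textit{semiconjugate} to $R_\alpha$ if $h\circ f=R_\alpha\circ h$ for some continuous surjection $h:\T^2\to\T^2$. The sets $h^{-1}(z)$ are the \textit{fibers}. Norton and Sullivan \cite{NS} asked whether smoothness of $f$ forces them to be points.

Passeggi and Sambarino \cite{PS}, building on \cite{McS}, constructed for each $r<3$ a minimal $C^r$ example whose nontrivial fibers are arcs in the leaves of an invariant foliation. (A topological example is in \cite{R1}.) Their vector $\alpha$ is algebraic and depends on $r$. Their maps have zero entropy and the following properties. They are \textit{sensitive}: for some $\delta>0$, each point is a limit of points whose forward orbits get $\delta$-apart from its own. They have \textit{Li-Yorke chaos}: there is an uncountable \textit{scrambled} set, meaning that $\liminf_{j\to+\infty} d(f^jp,f^jp')=0<\limsup_{j\to+\infty} d(f^jp,f^jp')$ for all $p\ne p'$ in it. They are \textit{point-distal and non-distal}: some points $p$, but not all, satisfy $\inf_{j\in\Z}d(f^jp,f^jp')>0$ for every $p'\neq p$.

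These maps are uniquely ergodic, and it is asked in \cite{PS} whether a minimal diffeomorphism semiconjugate to an ergodic translation can have more than one invariant measure. Homeomorphisms can (\cite{R2}, \cite{BCL}). The smooth minimal, non uniquely ergodic skew products of \cite{F} and \cite{Kar} are built over a rotation of lower dimension, so they do not answer the question.

The closest later results are those of Wang and Zhang \cite{WZ} and of Wang and Yang \cite{WY}. They found minimal area preserving diffeomorphisms, respectively $C^\infty$ and real analytic, which are semiconjugate but not conjugate to a translation. Both use the Anosov-Katok method \cite{AK}, in which $\alpha$ comes out of the construction as a rapid limit of rational vectors. To our knowledge, the literature contains neither a $C^3$ example over a Diophantine translation nor an answer to the question on invariant measures. We prove:

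\begin{mainteo}
For every totally irrational $\alpha\in\R^2$ there are two $C^\infty$ diffeomorphisms $f_A,f_B$ of $\T^2$ such that, for $f=f_A$ and for $f=f_B$:
\begin{itemize}
\item $f$ is minimal.
\item $f$ is isotopic and semiconjugate to $R_\alpha$, and is not conjugate to a translation. The semiconjugacy is homotopic to the identity, its fibers are connected, and some of them are points.
\item $f$ has zero entropy, is sensitive and has Li-Yorke chaos.
\item $f$ is point-distal and non-distal.
\end{itemize}
Moreover:
\begin{itemize}
\item[(A)] $f_A$ preserves a minimal linear foliation. Each fiber is a point or a segment in a leaf, and uncountably many fibers are nontrivial. The map $f_A$ is uniquely ergodic.
\item[(B)] $f_B$ has uncountably many ergodic invariant probabilities. For Lebesgue almost every $z$, the fiber over $z$ contains an uncountable scrambled set.
\end{itemize}
\end{mainteo}

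Thus $f_A$ has every property in the main theorem of \cite{PS}, with $r=\infty$ and no condition on $\alpha$, and $f_B$ answers the question of \cite{PS} in the same generality. If $\alpha$ is not prescribed, the answer is also positive in the analytic category.

\begin{anteo}
For some totally irrational $\alpha$ there is a real analytic, area preserving diffeomorphism with all the properties of $f_B$.
\end{anteo}

We do not know whether analytic examples exist for every $\alpha$, or whether all the nontrivial fibers of $f_B$ can be made arcs.

Our maps are limits of $H_nR_\alpha H_n^{-1}$, where $H_n$ is modified along towers as in the Denjoy-Rees technique (\cite{R2}, \cite{BCL}). Smoothness comes from the following mechanism. On some levels of the towers $H_n$ is a very strong contraction, so a large modification of $H_n$ can be started or stopped there by a tiny perturbation of $H_nR_\alpha H_n^{-1}$. A thin tower of the next generation meets these levels many times, and this is enough to build still stronger contractions inside it. The identities that we use are of the kind familiar from the study of distortion elements (\cite{CF}, \cite{Av}). The measures in (B) are separated by a limit of almost invariant characters, an idea that goes back to \cite{F}.

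Section \ref{secconj} contains the construction of the conjugacies $H_n$. In Section \ref{seclimit} we obtain the dynamical properties of the limit map. Section \ref{secsmooth} proves that the limit is smooth, and ends with the proof of the Analytic Theorem.

\section{On the sequence of conjugacies.}\label{secconj}

Fix a totally irrational $\alpha$ and write $R=R_\alpha$. We denote by $|\cdot|$ the maximum norm and by $\|\cdot\|$ the distance to the integer lattice. The symbol $\log$ means the logarithm in base $10$. Constants $C_r$ depend only on $r$ and on some fixed bump functions. All diffeomorphisms are $C^\infty$. Setting $[G,R]=GRG^{-1}R^{-1}$, we have
\begin{equation}\label{comm}
(HG)R(HG)^{-1}=\big(H[G,R]H^{-1}\big)\circ HRH^{-1}.
\end{equation}

\subsection{Some diffeomorphisms of the line.}

Fix two smooth vector fields supported in $(-2,2)$ which on $[-1,1]$ are equal to $-x\ln 10$ and to $1$, respectively. For $c\in\R$ and $a>0$, let $g^t_{c,a}$ and $\varphi^t_{c,a}$ be their flows conjugated by $x\mapsto c+ax$. So $g_{c,a}=g^1_{c,a}$ is the homothety of center $c$ and ratio $1/10$ on $[c-a,c+a]$. We agree that $g^t_{c,0}=\id$. Define the \textit{dipoles}
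$$d_{\xi,b,u}=g_{\xi,b}\circ g_{\xi+5ub,b}^{-1}\quad(0\le u\le1),\qquad d_{\xi,b}=d_{\xi,b,1}.$$
They are supported in $[\xi-2b,\xi+7b]$. Also $d_{\xi,b,0}=\id$, and $d_{\xi,b}=g_{\xi,b}$ on $[\xi-2b,\xi+2b]$.

Let $B(a)=\{a/100,a/1000\}$. For an integer $m\geq1$ and $b\in B(a)\cup\{0\}$ set
$$A_{c,a,b}^{(m)}=g_{c,a}^m\circ g_{c,b}^{-1},\qquad
V_b^t=\big(A_{c,a,b}^{(m)}\big)^{-1}\circ\varphi_{c,a}^{10^{-m}t/a}\circ A_{c,a,b}^{(m)}.$$
Both maps are supported in $[c-2a,c+2a]$.

\begin{lema}\label{three}
Let $b\in B(a)$, $|\xi-c|\le a/4$, $t=\xi-c$ and $t'=t+5ub$. Then
$$d_{\xi,b,u}=V_0^{t}\circ V_b^{t'-t}\circ V_0^{-t'}.$$
Exchanging $t$ and $t'$ gives $d_{\xi,b,u}^{-1}$.
\end{lema}

\begin{proof}
If $|t|\le a/2$, then $V_0^t$ is the translation by $t$ on $[c-a/2,c+a/2]$, and hence $V_0^tg_{c,b}V_0^{-t}=g_{c+t,b}$. Since $V_b^{t'-t}=g_{c,b}V_0^{t'-t}g_{c,b}^{-1}$, the product equals $g_{c+t,b}\,g_{c+t',b}^{-1}$.
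\end{proof}

In turn, dipoles produce the maps $A^{(m)}$ at smaller scales, with any exponent.

\begin{lema}\label{reproduce}
Let $a'=10^{-e}a$ with $e\ge3$ an integer, and let $b'\in B(a')\cup\{0\}$. On $[c-2a',c+2a']$, the map $A^{(m)}_{c,a',b'}$ coincides with a product of at most $(m+1000)(2e+1)$ maps $d_{\xi,b}^{\pm1}$ with $b\in B(a)$ and $|\xi-c|\le5a'$.
\end{lema}

\begin{proof}
Let $b=a/1000$. As $d_{\xi,10b}$ is a homothety on $[\xi-10b,\xi+10b]$, we have
$$d_{\xi,10^{-i}b}=d_{\xi,10b}^{\,i}\,d_{\xi,b}\,d_{\xi,10b}^{-i}\qquad(i\ge0).$$
So each of $d_{\xi,a'}$ and $d_{\xi,b'}$ needs at most $2e+1$ factors. On $[c-2a',c+2a']$ we have $d_{c,a'}^m=g_{c,a'}^m$. If $b'\ne0$, the telescoping product
$$d_{c,b'}\,d_{c+5b',b'}\cdots d_{c+5a'-5b',b'}=g_{c,b'}\,g_{c+5a',b'}^{-1}$$
has at most $1000$ terms and equals $g_{c,b'}$ on that interval.
\end{proof}

Dipoles can also sweep a long interval to a prescribed place. Fix a smooth $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

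\begin{lema}\label{sweep}
Let $0<b\le L/100$ and $|\sigma|\le 2L/3$, and consider the points $\xi_j=jb/2$ of $[-L,L]$. Let $D_\sigma$ be obtained by applying the maps $d_{\xi_j,b,\vartheta((\sigma-\xi_j)/b)}$ in increasing order of $j$, and then the maps $d_{\xi_j,b,\vartheta((\xi_j-\sigma)/b)}$ in decreasing order of $j$. Then $D_\sigma([-L,L])\subset[\sigma-8b,\sigma+8b]$.
\end{lema}

\begin{proof}
We have $d_{\xi_j,b}(\xi_j-b)>\xi_{j+1}-b$. Hence in the first sweep the factors with $\xi_j\le\sigma-b$ push $-L$ to the right of $\sigma-2b$. The other nontrivial factors are supported in $[\sigma-8b,\sigma+8b]$, and no factor moves $L$. So $[-L,L]$ goes into $[\sigma-8b,L]$. The second sweep fixes $\sigma-8b$. Since $d_{\xi_j,b}(\xi_j+b)<\xi_{j-1}+b$, the same argument shows that it sends $L$ into $(-\infty,\sigma+8b]$.
\end{proof}

\subsection{Choice of the scales.}

Set
$$\ep_n=10^{-n},\qquad \ell_n=10^{-n^2},\qquad a_n=\ell_{n+2}.$$
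Thus $\ell_{n+1}=\ep_n^2\ell_n/10$ and $a_n=10^{-2n-3}\ell_{n+1}=10^{2n+5}a_{n+1}$.

We define by induction integers $N_n\ge10^{2^n}$, heights $T_n$, slopes $s_n\in[0,1/2]$ and vectors $k_n\in\Z^2$. Let $n_0$ be a large constant, and start with $N_{n_0-1}=10^{2^{n_0}}$ and $s_{n_0-1}=0$. The numerical inequalities below hold for all large $n$, since $N_n$ eventually exceeds any fixed power of $10^{n^2}$. We take $n_0$ so that they hold for $n\ge n_0-1$.

Suppose that $N=N_n$ and $s_n$ are given. There are two cases.
\begin{itemize}
\item Step $n$ is \textit{nonresonant} if $\|j\alpha\|\ge N^{-n^3}$ for $1\le j\le N^8$. Then put $\eta=N^{-n^3}$ and $T_{n+1}=2N^6$.
\item Otherwise it is \textit{resonant}. Let $q\le N^8$ be the least positive integer with $\eta:=\|q\alpha\|<N^{-n^3}$. Write $\alpha=\bar\alpha+v/q$ with $q\bar\alpha\in\Z^2$ and $|v|=\eta$. By minimality, $\bar\alpha$ has order $q$ in $\T^2$. Put $T_{n+1}=2\lfloor\eta^{-1+1/(2n)}\rfloor$.
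\end{itemize}
In both cases let
$$N_{n+1}=\lceil\eta^{-5}\rceil,\qquad m_{n+1}=\lceil(\log N_{n+1})^2\rceil .$$
The symbols $N,\eta,q,\bar\alpha,v$ will always refer to step $n$. Note that $NT_{n+1}\le1/(2\eta)$, so that $T_{n+1}\le N_{n+1}^{1/5}\le T_{n+2}$. Moreover
\begin{equation}\label{noreturn}
\|j\alpha\|\ge\eta\quad\text{for }1\le j\le NT_{n+1}.
\end{equation}
Indeed, in the resonant case $\|j\alpha\|$ equals $j\eta/q$ if $q$ divides $j$, and is at least $1/(2q)$ otherwise.

\begin{lema}\label{char}
There is $k_n=(k_n',k_n'')\in\Z^2$ such that
$$|k_n'+s_nk_n''|\le1,\qquad N^n\le k_n''\le N^{n+16},\qquad T_{n+1}\|k_n\cdot\alpha\|\le1/N.$$
\end{lema}

\begin{proof}
In the nonresonant case, two of the vectors $(-\lfloor iN^ns_n\rfloor,iN^n)$, $0\le i\le N^8$, have scalar products with $\alpha$ that are $N^{-8}$-close modulo $1$. Take their difference. In the resonant case, Dirichlet's theorem gives integers $l$ and $1\le i\le q$ with $|l+iN^ns_n|\le1/q$. Take $k_n=q(l,iN^n)$. Then $\|k_n\cdot\alpha\|\le2k_n''\eta$, while $T_{n+1}\eta\le2N^{-n^2/2}$.
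\end{proof}

Let $\tau=3/(\ell_{n+1}k_n'')$, so that $N^{-n-16}\le\tau\le N^{1-n}/2$. Enumerate the rational numbers by the integers $n\ge n_0-1$. Choose $s_{n+1}\in[s_n+\tau,s_n+2\tau]$ at distance at least $\tau/100$ from the $n$-th rational, and such that
$$|w_2-s_{n+1}w_1|\ge\frac{\tau|w|}{4j^2}\quad\text{whenever }j\ge1,\ w\in j\alpha+\Z^2,\ |w|<\tfrac12 .$$
This is possible because each $j$ gives at most one $w$, which excludes nothing if $|w_1|\le|w_2|$ and an interval of length $\tau/(2j^2)$ otherwise, and $\pi^2/12+1/50<1$. The induction is complete, and
\begin{equation}\label{kappa}
\delta_n:=s_{n+1}-s_n\in[0,N_n^{1-n}],\qquad
\kappa_n:=k_n'+s_{n+1}k_n''\in\Big[\frac2{\ell_{n+1}},\frac7{\ell_{n+1}}\Big].
\end{equation}
The limit $s_\infty=\lim s_n$ satisfies $|s_\infty-s_{n+1}|\le2N_{n+1}^{-n}$. Hence it is irrational, and for both $s=s_{n+1}$ and $s=s_\infty$ we have
\begin{equation}\label{transv}
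|w_2-sw_1|\ge\frac{|w|}{j^2N^{2n}}\quad\text{if }1\le j\le NT_{n+1},\ w\in j\alpha+\Z^2,\ |w|<\tfrac12 .
\end{equation}

For $f_B$ we use the slopes $s_n$. \textit{For $f_A$ we replace from now on every $s_n$ by $s_\infty$.} Then $\delta_n=0$, and the vectors $k_n$ are not used. The rest of this section applies to both cases.

\subsection{Columns and cycles.}

Define the parallelograms
\begin{align*}
Q_n&=\{x(1,s_n)+y(0,1):\ |x|<\ell_n,\ |y|<1/N_n\},\\
P_n&=\{x(1,s_{n+1})+y(0,1):\ |x|<\ep_n\ell_n,\ |y|<N_n^{-4n}\}.
\end{align*}
On a translate of either one we use the coordinates $(x,y)$, measured from its center, and we keep this notation for points outside it. By \eqref{kappa},
\begin{equation}\label{nest}
Q_{n+1}\subset\tfrac{\ep_n}{10}P_n,\qquad P_n\subset\ep_nQ_n.
\end{equation}

An \textit{$n$-column} is a family of pairwise disjoint sets $z+i\alpha+Q_n\subset\T^2$, $0\le i<T_n$, called its \textit{levels} and ordered by $i$. At a resonant step, a \textit{cycle} is a family of pairwise disjoint \textit{boxes} $z+j\bar\alpha+P_n$, $0\le j<q$. The \textit{core} of such a level or box is the concentric copy scaled by $1-4\ep_n$.

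\begin{lema}\label{castle}
There is a family $\mathcal C_{n+1}$ of disjoint $(n+1)$-columns, of total area at least $1-\ep_n$, which contains the \emph{central column} $\{i\alpha+Q_{n+1}:-T_{n+1}/2\le i<T_{n+1}/2\}$. If step $n$ is resonant, there is also a family of disjoint cycles, of total area at least $1-\ep_n$, which contains the \emph{central cycle} $\{j\bar\alpha+P_n\}$.
\end{lema}

\begin{proof}
Let $\lambda=\ep_n^{-2}$. Consider a lattice $\Lambda\subset\R^d$, $d\le3$, and an open parallelepiped $\Pi$ centered at $0$ with $\Lambda\cap\lambda\Pi=\{0\}$. Tile $\R^d$ by the grid of translates of $\Pi$. In linear coordinates where $\Pi=(-1,1)^d$, the open Voronoi cell $\Omega$ of $\Lambda$ is convex and contains the open Euclidean ball of radius $\lambda/2$. So every tile that meets $(1-4\sqrt d/\lambda)\Omega$ lies in $\Omega$. These tiles include $\Pi$, embed disjointly in $\R^d/\Lambda$, and fill a proportion at least $1-21/\lambda\ge1-\ep_n$ of it.

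For the columns take $\Lambda=\{(l-j\alpha,j):l\in\Z^2,j\in\Z\}$ and $\Pi=Q_{n+1}\times(-T_{n+1}/2,T_{n+1}/2)$. By \eqref{noreturn} and \eqref{transv}, a nonzero element of $\Lambda\cap\lambda\Pi$ would have $|y|\ge\eta^3N^{-2n}>\lambda/N_{n+1}$, which is absurd. The map $(z,t)\mapsto(z+\lfloor t\rfloor\alpha,t-\lfloor t\rfloor)$ identifies $\R^3/\Lambda$ with $\T^2\times[0,1)$ and preserves volume. As $T_{n+1}$ is even, each tile becomes a column times the unit interval.

For the cycles take $\Lambda=\Z^2+\Z\bar\alpha$ and $\Pi=P_n$. A nonzero element of $\Lambda\cap\lambda\Pi$ has norm at least $1/q$ and is $\eta$-close to $j\alpha+\Z^2$ for some $1\le j<q$. By \eqref{transv} it would have $|y|\ge(2q^3N^{2n})^{-1}-2\eta>\lambda N^{-4n}$, which is again absurd.
\end{proof}

From now on all columns and cycles belong to these families.

\subsection{Stations and words.}

The next property is our induction hypothesis.

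\begin{defi}\label{equipped}
An $n$-column is \textit{equipped} for a diffeomorphism $H$ if:
\begin{enumerate}
\item $H$ is the identity on one of its levels.
\item For each $b\in B(a_n)$ and each $c\in\frac{a_n}4\Z$ with $|c|\le(1-2\ep_n)\ell_n$, there are three levels, in increasing order, on which
$$H(x,y)=\big(A^{(m_n)}_{c,a_n,b'}(x),\,y-\delta_nx\big)\quad\text{for }|x-c|\le2a_n,\ |y|\le\frac{1-2\ep_n}{N_n},$$
with $b'=0,b,0$ respectively.
\end{enumerate}
\end{defi}

The term $\delta_nx$ prepares for the change of slope at the next stage. At step $n$ put $m=m_n$ if the step is nonresonant, and $m=m_{n+1}$ if it is resonant. In the first case $N_{n+1}=N^{5n^3}$ and $\log N\ge2^n$, so in both cases
\begin{equation}\label{power}
10^{-m}\le N_{n+1}^{-n^2}.
\end{equation}

\begin{defi}\label{station}
A set of consecutive levels of an $(n+1)$-column is a \textit{station} for $H$ if:
\begin{enumerate}
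\item $H$ is the identity on one of them.
\item For each $b\in B(a_n)$ and each $|\xi|\le(1-\ep_{n+1})\ell_{n+1}$, there are an affine function $c$, with $|c(y)-\xi|\le a_n/4$ for $|y|<1/N_{n+1}$, and three of the levels, in increasing order, on which
$$H(x,y)=\Phi\big(A^{(m)}_{c(y),a_n,b'}(x),\,y\big)\quad\text{for }|x-c(y)|\le2a_n,$$
with $b'=0,b,0$ respectively. Here $\Phi(x,y)=(x,y-\delta x+y_1)$ for some constants $y_1$ and $|\delta|\le1$.
\end{enumerate}
Let $W=N_nm_{n+1}$. A level is \textit{working} for $H$ if its column contains $W$ disjoint stations below it and $W$ disjoint stations above it.
\end{defi}

Fix smooth functions $\chi_n,\tilde\chi_n:\R\to[0,1]$ supported in $(-1,1)$, with $r$-th derivatives bounded by $C_r\ep_n^{-r}$, such that $\chi_n=1$ on $[-1+\ep_n,1-\ep_n]$ and $\tilde\chi_n=1$ on the support of $\chi_n$. By \eqref{kappa}, the shear
$$S_n(x,y)=\big(x,\ y-\delta_nx\,\chi_n(x/\ell_n)\chi_n(N_ny)\big)$$
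is a compactly supported diffeomorphism of $Q_n$.

A \textit{letter} is a compactly supported diffeomorphism of $Q_{n+1}$ of the form
$$(x,y)\mapsto\big(d^{\pm1}_{\xi,b,u(y)}(x),y\big),\qquad u(y)=\chi_{n+1}(N_{n+1}y)\,u_0(y),$$
where $b\in B(a_n)$, $|\xi|\le(1-\ep_{n+1})\ell_{n+1}$, and $u_0:\R\to[0,1]$ satisfies $|u_0^{(r)}|\le C_rN_{n+1}^{2nr}$ for all $r$. A \textit{word} is a composition of letters. A product of maps $d_{\xi,b}^{\pm1}$ defines a word, by taking $u_0=1$.

\begin{prop}\label{program}
Let $H$ be a diffeomorphism. Consider some $(n+1)$-columns, each having a working level for $H$, and assign to each a word of at most $10^{3n}$ letters. Then there is a diffeomorphism $G$, supported in these columns and preserving each level, such that:
\begin{enumerate}
\item On the working levels of each column, $G$ is the assigned word.
\item These columns are equipped for $HG$.
\item For each $r$, the map $H[G,R]H^{-1}$ is $1/N_n$-close to the identity in $C^r$, once $n$ exceeds a bound depending only on $r$.
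\end{enumerate}
\end{prop}

\begin{proof}
We define $G$ on the $i$-th level of a column as a compactly supported diffeomorphism $G_i$ of $Q_{n+1}$. Starting from $G_{-1}=\id$, we prescribe the \textit{increments} $G_iG_{i-1}^{-1}$. They are the identity unless otherwise stated. A station allows any one of the following operations.
\begin{itemize}
\item \textit{Apply $S_{n+1}^{\pm1}$.} Use it as the increment on a level where $H=\id$.
\item \textit{Apply a letter.} Take $c(y)$ and the three levels given by Definition \ref{station} for its parameters $\xi,b$. Put
$$t(y)=\tilde\chi_{n+1}(N_{n+1}y)(\xi-c(y)),\qquad t'(y)=t(y)+5bu(y),$$
exchanging them if the exponent of the letter is $-1$. On the three levels use as increments $V_0^{-t'(y)}$, $V_b^{t'(y)-t(y)}$ and $V_0^{t(y)}$, acting on $x$, with parameters $c(y),a_n,m$. Where $u(y)\neq0$ their composition is the letter, by Lemma \ref{three}. Where $u(y)=0$ we have $t=t'$, and both the composition and the letter are the identity.
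\item \textit{Pause.} Do nothing. On one level of the station, $HG$ is then equal to the current map $G_i$.
\end{itemize}

Use the $W$ stations below the lowest working level as follows. First apply $S_{n+1}$. Then go in order through the maps $A^{(m_{n+1})}_{c,a_{n+1},b'}$ required by Definition \ref{equipped}. For each of them, apply letter by letter the word given by Lemma \ref{reproduce} with $e=2n+5$, pause, and apply the inverse word. Next apply $S_{n+1}^{-1}$ and pause. Finally apply the assigned word. There are $O(10^{4n})$ required maps, so the number of operations is at most $10^{5n}m_{n+1}\le W$. The pauses give (2), and (1) is clear.

Use the stations above the highest working level to apply the inverse of the assigned word. Then $G$ is the identity on the top level. Hence $[G,R]$ equals the increment on each level, and is the identity outside the columns. From this description we prove (3) in Section \ref{secsmooth}.
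\end{proof}

\subsection{Existence of stations.}

Let $\E_n$ be a family of $n$-columns equipped for a diffeomorphism $H_n$. Let $U_n$ be the union of the cores of their levels.

\begin{lema}\label{nonres}
Suppose that step $n$ is nonresonant. A level of an $(n+1)$-column is working for $H_n$ if at least $N^3$ levels below it and $N^3$ levels above it meet $U_n$.
\end{lema}

\begin{proof}
Let a level $E$ meet the core of a level $z+Q_n$ of a column of $\E_n$. By \eqref{nest}, $E\subset z+(1-3\ep_n)Q_n$. So $E$ is one of $T_n$ consecutive iterates which run through that $n$-column, all with the same center $(x_0,y_0)$ in its coordinates. Call these iterates a \textit{passage}. Different passages are disjoint.

A passage contained in the $(n+1)$-column is a station. Indeed, given $\xi$ and $b$, take $c\in\frac{a_n}4\Z$ nearest to $x_0+\xi$. The point $(x,y)$ of a level of the passage has coordinates $(x_0+x,y_0+y+\delta_nx)$ in the $n$-column. So the formula of Definition \ref{equipped} becomes that of Definition \ref{station}, with $c(y)=c-x_0$ and $\Phi(x,y)=(x,y-\delta_nx-\delta_nx_0)$.

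Among the levels that meet $U_n$ and lie below a given level, all but at most $2T_n$ belong to complete passages below it. The same holds above it. Finally $(W+2)T_n\le N^3$, because $m_{n+1}\le N$ and $T_n\le N^{1/5}$.
\end{proof}

At a resonant step the exponent $m_n$ may be too small for \eqref{power}. We use instead the fact that $R^q$ is very close to the identity, which lets us create new stations.

\begin{lema}\label{res}
Suppose that step $n$ is resonant, and let $\mathcal Z$ be a family of cycles, each of which meets $U_n$. There is a diffeomorphism $J$ supported in these cycles such that:
\begin{enumerate}
\item $J$ moves each point by a vector $x(1,s_{n+1})$ with $|x|\le4a_n$.
\item If an $(n+1)$-column meets the core of a box of $\mathcal Z$, then all its levels, except at most the first and last $T_{n+1}/N$, are working for $H_nJ$.
\item If the central cycle is in $\mathcal Z$, then $J=\id$ on $i\alpha+Q_{n+1}$ for $0\le i\le N^3$.
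\item For each $r$, the map $H_n[J,R]H_n^{-1}$ is $1/N_n$-close to the identity in $C^r$, once $n$ exceeds a bound depending only on $r$.
\end{enumerate}
\end{lema}

\begin{proof}
We treat each cycle separately. One of its boxes meets the core of a level of $\E_n$. Move along that column to a level where $H_n=\id$. Replacing $\alpha$ by $\bar\alpha$ in this motion causes an error of at most $T_n\eta$. So by \eqref{nest} the cycle has a box $P$ on which $H_n=\id$.

In the coordinates of $P$ write $v=(\theta\omega,\omega)$. By \eqref{transv},
$$\eta N^{-3n}\le|\omega|\le2\eta,\qquad|\theta|\le N^{3n}.$$
Let $\beta=\eta^{1/n}$. Divide the $y$-axis into \textit{bands} of length $\beta$, centered at the points of $\beta\Z$. Make a list of \textit{tasks}: first an idle task, and then $(c,0),(c,b),(c,0)$ for each $b\in B(a_n)$ and each $c\in\frac{a_n}4\Z$ with $|c|\le(1-2\ep_n)\ep_n\ell_n$. The list has at most $N$ entries. Assign them periodically to the bands, in the direction of $\omega$, so that the band centered at $0$ is idle.

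Fix two bump functions $\psi_1,\psi_2$ supported in the interior of an interval, with $\psi_1=1$ on its middle third and $\psi_2=1$ near the support of $\psi_1$. Rescale them to each band. On a band that has task $(c,b')$ and lies in $|y|\le(1-\ep_n)N^{-4n}$, set
$$\Gamma(x,y)=\Big(g^{m\psi_1(y)}_{c+\theta y,a_n}\circ g^{-\psi_2(y)}_{c+\theta y,b'}(x),\ y\Big).$$
Elsewhere set $\Gamma=\id$. Since $|\theta y|\le N^{-n}$, the support of $\Gamma$ lies in the closed concentric copy of $P$ scaled by $1-\ep_n$. Hence $R^j\Gamma R^{-j}$ is supported in $P+j\bar\alpha$ for $0\le j\le q$. Define $J=R^j\Gamma R^{-j}$ on $P+j\bar\alpha$ for $0\le j<q$. Then (1) holds. Moreover the cycle contributes to $[J,R]$ only the map
\begin{equation}\label{drift}
\Gamma\circ R_v\Gamma^{-1}R_v^{-1},
\end{equation}
which is supported in $P$. From this we prove (4) in Section \ref{secsmooth}.

Take a column as in (2). As $T_{n+1}\eta\le2N^{-n^2/2}$, every $q$-th level lies in the copy of $P$ scaled by $1-3\ep_n$, where $H_nJ=\Gamma$. These levels advance by $v$, so their centers $(x_0,y_0)$ have a common value $x_*=x_0-\theta y_0$. Both $|\omega|$ and $1/N_{n+1}$ are much smaller than $\beta$, so each band that these levels cross contains one of them in its middle third. Within any $\lceil N^{4n}\beta/\eta\rceil$ consecutive levels of the column, they cross two full periods of bands.

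Such a set of consecutive levels is a station. An idle band gives the first condition. For the second, take $c\in\frac{a_n}4\Z$ nearest to $x_*+\xi$, the function $c(y)=c-x_*+\theta y$, and $\Phi=\id$. Since $m_{n+1}$ and $2N^{4n+2}$ are both at most $\eta^{-1/(4n)}$, we have $W\lceil N^{4n}\beta/\eta\rceil\le T_{n+1}/N$. This proves (2).

For (3), choose $0\le j<q$ such that $P=(i-j)\bar\alpha+P_n$. In the coordinates of $P$, the set $R^{-j}(i\alpha+Q_{n+1})$ has center $(i-j)v/q$. So it lies in the idle band centered at $0$.
\end{proof}

\subsection{The induction.}\label{induction}

Choose a family $\E_{n_0}\subset\mathcal C_{n_0}$. Its columns have more levels than Definition \ref{equipped} requires. On as many distinct levels as needed, let $H_{n_0}$ be $S_{n_0}$ followed by
$$(x,y)\mapsto\big(g^{m_{n_0}\chi}_{c,a_{n_0}}\circ g_{c,b'}^{-\chi}(x),\,y\big),\qquad\chi=\chi_{n_0}(N_{n_0}y).$$
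Let $H_{n_0}=\id$ elsewhere. Then the columns of $\E_{n_0}$ are equipped for $H_{n_0}$.

Suppose that $H_n$ and $\E_n$ are given. If step $n$ is resonant, choose $\mathcal Z$ and take $J$ from Lemma \ref{res}. Otherwise let $J=\id$. Choose a family $\E_{n+1}\subset\mathcal C_{n+1}$ of columns having working levels for $H_nJ$, and assign words to them. Take $G$ from Proposition \ref{program} with $H=H_nJ$, and set
$$F_{n+1}=JG,\qquad H_{n+1}=H_nF_{n+1},\qquad f_n=H_nRH_n^{-1}.$$
The columns of $\E_{n+1}$ are equipped for $H_{n+1}$, so the process continues.

\begin{prop}\label{converge}
Whatever the choices, $f_n$ converges in the $C^\infty$ topology to a diffeomorphism $f$.
\end{prop}

The proof is given in Section \ref{secsmooth}.

\section{The limit map on $\T^2$.}\label{seclimit}

The map $F_{n+1}$ moves points by vectors of $3Q_{n+1}$. So by \eqref{nest},
\begin{equation}\label{tail}
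(H_n^{-1}H_M)^{\pm1}(z)\in z+\ep_nQ_n\qquad(M\ge n).
\end{equation}
Therefore $H_n^{-1}$ converges uniformly to a continuous map $h$, and $hf=Rh$. The map $h$ is close to the identity, hence homotopic to it and onto. Likewise $f$ is $C^0$-close to $R$, hence isotopic to it. Furthermore
\begin{equation}\label{fiber}
h^{-1}(z)=\bigcap_nH_n\big(z+\overline{Q_n}\big).
\end{equation}
This is a decreasing intersection of closed discs, so the fibers are connected.

Call $p$ an \textit{injectivity point} if $h^{-1}(h(p))=\{p\}$. We will use that $\diam h^{-1}(z)$ is upper semicontinuous in $z$. Most of the Main Theorem reduces to the following general facts.

\begin{lema}\label{general}
Let a $C^\infty$ diffeomorphism $f$ of $\T^2$ be semiconjugate by $h$ to an ergodic translation $R$. Suppose that the injectivity points are dense.
\begin{enumerate}
\item $f$ is minimal and point-distal, and has zero entropy. Any two points in a fiber satisfy $\liminf_{j\to+\infty}d(f^jp,f^jp')=0$.
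\item If $f$ has Li-Yorke chaos, then it is sensitive, non-distal, and not conjugate to a translation.
\item If $f$ has uncountably many ergodic measures, then almost every fiber contains an uncountable scrambled set.
\end{enumerate}
\end{lema}

\begin{proof}
(1) A nonempty compact invariant set projects onto $\T^2$. So it contains all injectivity points, and equals $\T^2$. Since $R$ is an isometry, points of different fibers stay apart, so injectivity points are distal. A $C^2$ diffeomorphism of a closed surface with positive entropy has a periodic point \cite{Kat}, and $f$ has none. Finally, the forward $R$-orbit of any $z$ accumulates on a point with trivial fiber, so $\liminf\diam f^j(h^{-1}(z))=0$.

(2) A scrambled pair shows that $f$ is neither distal nor equicontinuous. A minimal map which is not equicontinuous is sensitive \cite{AY}.

(3) The ergodic measures form an uncountable Polish space, which therefore carries a non-atomic probability. Consider the set of pairs $(\mu,h(p))$, with $\mu$ ergodic and $p$ generic for $\mu$. It is a continuous image of a Borel set, hence universally measurable. For each $\mu$ its section has full Lebesgue measure, because $h_*\mu=\Leb$. By Fubini's theorem, almost every fiber contains generic points of uncountably many measures. Points that are generic for different measures are not asymptotic, so by (1) we obtain an uncountable scrambled set.
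\end{proof}

\subsection{The uniquely ergodic example.}

\begin{teo}\label{teoA}
With all slopes equal to $s_\infty$, the choices in Section \ref{induction} can be made so that the injectivity points are dense, $f$ has Li-Yorke chaos, and \textup{(A)} holds.
\end{teo}

\begin{proof}
Let each $\E_n$ consist of the central column, and each $\mathcal Z$ of the central cycle. We check that the levels $i\alpha+Q_{n+1}$, $0\le i\le N^3$, are working, so that these choices are allowed. At a resonant step this follows from Lemma \ref{res}. At a nonresonant step, cut $\T^2$ into $16N^2$ equal squares. By the pigeonhole principle, at least $N^4/16$ integers $0\le i<N^6$ satisfy $\|i\alpha\|\le1/(4N)$. For these, $\pm i\alpha\in\frac12Q_n\subset U_n$, and Lemma \ref{nonres} applies.

Let $b_n=a_n/100$. At step $n$ assign the word defined by $d_{0,b_n}^{-(2n+5)}$.

\smallskip\noindent\textit{The foliation.} Every $H_n$ has a lift which maps each line of slope $s_\infty$ increasingly onto itself. So $f$ preserves the linear foliation of slope $s_\infty$, which is minimal because $s_\infty$ is irrational. Also, the lift of $h$ maps each of these lines monotonically onto itself. Hence the fibers are points or segments in leaves.

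\smallskip\noindent\textit{Unique ergodicity.} Each line contains only countably many points with nontrivial fiber. By Fubini's theorem, almost every fiber is a point. Every invariant probability projects to $\Leb$, so there is only one.

\smallskip\noindent\textit{Injectivity points.} The support of $F_{n+1}$ is covered by $T_{n+1}$ translates of $Q_{n+1}$ and at most $N_n^8$ translates of $P_n$. So the points $p$ whose leaf segment $p+[-1,1](1,s_\infty)$ meets this support form a set of area at most $5(T_{n+1}/N_{n+1}+N_n^{8-4n})$. These numbers are summable. By the Borel-Cantelli lemma, for almost every $p$ there is $n$ such that $h=H_n^{-1}$ on $p+[-\frac12,\frac12](1,s_\infty)$. Such a point $p$ is an injectivity point.

\smallskip\noindent\textit{A scrambled segment.} Let $\Delta_n\subset Q_n$ be given by $|x|\le b_n$, $|y|\le1/(2N_n)$. Let $I_n\subset\Delta_n$ be given by $|x|\le b_n/2$, $y=0$. By the choice of the word and Lemma \ref{res}(3),
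\begin{equation}\label{expand}
F_{n+1}\big(i\alpha+(x,y)\big)=i\alpha+\Big(\frac{b_n}{b_{n+1}}x,\,y\Big)\quad\text{for }(x,y)\in\Delta_{n+1},\ 0\le i\le N_n^3 .
\end{equation}
In particular the segment $I=H_n(I_n)$ does not depend on $n$, and $h(I)=\{0\}$.

Choose $1\le j_n\le16N_n^2$ with $\|j_n\alpha\|\le1/(4N_n)$. Then $j_n\to\infty$ and $I_n+j_n\alpha\subset\Delta_n$. By \eqref{expand}, $H_n^{-1}H_M$ commutes with $R^{j_n}$ on $I_M$ for every $M>n$. Hence $f^{j_n}=f_n^{j_n}$ on $I$. On $\Delta_n$, the map $H_{n_0}^{-1}H_n$ is $(x,y)\mapsto(b_{n_0}x/b_n,y)$. So $H_{n_0}^{-1}f^{j_n}H_{n_0}$ moves the points of $I_{n_0}$ by at most $1/(b_nN_n)$, which tends to $0$. Thus $f^{j_n}\to\id$ uniformly on $I$. With Lemma \ref{general}(1), this shows that $I$ is scrambled.

It also shows that the set $\{j\alpha:\diam f^j(I)>\frac12\diam I\}$ has no isolated point. Its closure is uncountable, and by semicontinuity all fibers over the closure are nontrivial.
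\end{proof}

\subsection{The example with uncountably many ergodic measures.}

The proof above shows that a constant slope always leads to unique ergodicity. We now use the varying slopes. They make the character $k_n$ almost constant along the long sides of $Q_n$, while it goes around the circle along those of $Q_{n+1}$.

\begin{teo}\label{teoB}
With the slopes $s_n$, the choices in Section \ref{induction} can be made so that the injectivity points are dense and $f$ has uncountably many ergodic measures.
\end{teo}

\begin{proof}
\textit{The families.} Fix a dense sequence $(p_i)_{i\geq1}$ in $\T^2$, and let $\E_{n_0}=\mathcal C_{n_0}$. At step $n$, discard every cycle and every $(n+1)$-column that meets one of the sets $H_n^{-1}(p_i)+\overline{Q_{n+1}}$, $i\le n$. By comparison of areas, each of these sets meets at most $9$ cycles and $9$ columns. Each cycle or column has area at most $1/N_n$, so the discarded area is at most $\ep_n$. Let $\mathcal Z$ consist of the remaining cycles that meet $U_n$. Let $\E_{n+1}$ consist of the remaining columns that have a working level.

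For $n\ge\max(i,n_0)$, the point $\zeta=H_n^{-1}(p_i)$ does not depend on $n$, and $F_{n+1}$ is the identity on $\zeta+\overline{Q_{n+1}}$. By \eqref{fiber}, $h^{-1}(\zeta)=\{p_i\}$. So every $p_i$ is an injectivity point.

Let $K_{n_0}=U_{n_0}$, and let $K_{n+1}\subset U_{n+1}$ be the union of the cores of the working levels of $\E_{n+1}$. We claim that
$$\Leb(U_n\setminus K_{n+1})\le14\ep_n.$$
The complement of the cores of the levels of the remaining columns has area at most $3\ep_n$. It remains to bound the part of $U_n$ that lies in non-working levels. At a nonresonant step, Lemma \ref{nonres} bounds it by $2N^3/T_{n+1}\le\ep_n$. At a resonant step, the part of $U_n$ outside the cores of the boxes of $\mathcal Z$ has area at most $10\ep_n$, and Lemma \ref{res}(2) bounds the rest by $2/N\le\ep_n$. This proves the claim. Since $\Leb(K_{n_0})\ge1-2\ep_{n_0-1}$, the set $K=\bigcap_nK_n$ has area at least $1/2$.

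\smallskip\noindent\textit{The words.} Let $\rho_n(z)=\|k_n\cdot z\|\in[0,\frac12]$. Consider a column of $\E_{n+1}$ whose first level has center $z_0$. Let $z$ have coordinates $(x,y)$ in any of its levels. By Lemma \ref{char} and \eqref{kappa} we have, modulo $1$,
\begin{equation}\label{phases}
\begin{aligned}
k_n\cdot z&=k_n\cdot z_0+\kappa_nx+e,&\qquad|e|&\le2/N_n,\\
k_{n+1}\cdot z&=k_{n+1}\cdot z_0+k_{n+1}''y+e',&|e'|&\le2\ell_{n+1}.
\end{aligned}
\end{equation}
Choose $x_0$ with $|x_0|\le1/(2\kappa_n)$ and $k_n\cdot z_0+\kappa_nx_0\in\Z$. Let $\nu:\R/\Z\to[0,\frac12]$ be a mollification of $\|\cdot\|$ with $|\nu-\|\cdot\||\le\ep_n$ and $|\nu^{(r)}|\le C_r\ep_n^{-r}$. Put
$$\sigma(y)=x_0+\kappa_n^{-1}\,\nu(k_{n+1}\cdot z_0+k_{n+1}''y).$$
By \eqref{kappa}, $|\sigma(y)|\le\ell_{n+1}/2$. Take $D_{\sigma(y)}$ from Lemma \ref{sweep}, with $L=(1-\ep_{n+1})\ell_{n+1}$ and $b=a_n/100$. Assign to the column the corresponding word, whose functions $u_0$ are $\vartheta(\pm(\sigma(y)-\xi_j)/b)$. It has at most $10^{3n}$ letters. The bounds on $u_0^{(r)}$ hold because $k_{n+1}''/(\ep_nb)\le N_{n+1}^{2n}$.

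Let $z\in K_{n+1}+\ep_{n+1}Q_{n+1}$. Then $z$ lies in a working level, at a point where $|x|\le L$ and $\chi_{n+1}(N_{n+1}y)=1$. The map $G$ brings $x$ within $a_n$ of $\sigma(y)$. The map $J$ then changes $k_n\cdot G(z)$ by at most $4a_n\kappa_n$. As $a_n\kappa_n\le\ep_n^2$, we get from \eqref{phases} that
\begin{equation}\label{steer}
|\rho_n(F_{n+1}z)-\rho_{n+1}(z)|\le2\ep_n.
\end{equation}
If $z\in K$ and $M>n$, then by \eqref{tail} this applies to $H_{n+1}^{-1}H_M(z)$. Summing, we obtain
\begin{equation}\label{chain}
|\rho_n(H_n^{-1}H_Mz)-\rho_M(z)|\le3\ep_n\qquad(z\in K,\ n_0\le n\le M).
\end{equation}

\smallskip\noindent\textit{The measures.} Let $\pi_M$ be the image of $\Leb$ under $z\mapsto(H_M(z),\rho_M(z))$. Let $\pi$ be a weak limit point of these probabilities on $\T^2\times[0,\frac12]$. Its second marginal is uniform, since $k_M\ne0$. It is invariant under $f\times\id$, because $f_MH_M=H_MR$, $f_M\to f$ and $|\rho_M\circ R-\rho_M|\le\|k_M\cdot\alpha\|\to0$. So if we disintegrate $\pi$ over the second coordinate $t$, almost every conditional measure $\mu_t$ is $f$-invariant.

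Consider the compact set
$$Y=\{(p,t):\ |\rho_n(H_n^{-1}p)-t|\le3\ep_n\text{ for all }n\ge n_0\}.$$
By \eqref{chain}, any finite number of these closed conditions hold with $\pi_M$-probability at least $1/2$ for large $M$. Hence $\pi(Y)\ge1/2$. So the section $Y_t=\{p:(p,t)\in Y\}$ has $\mu_t(Y_t)>0$ for a set of $t$ of positive measure. By ergodic decomposition, uncountably many of the sets $Y_t$ have positive mass for some ergodic measure.

The sets $Y_t$ are pairwise disjoint, because $t=\lim\rho_n(H_n^{-1}p)$ on $Y_t$. So one probability gives positive mass to at most countably many of them. Therefore there are uncountably many ergodic measures.
\end{proof}

\begin{obs}
If $(\alpha,\alpha')\in\R^2\times\R^{d-2}$ is totally irrational, the injectivity points of $h\times\id$ are dense, so $f_B\times R_{\alpha'}$ is minimal. Thus minimal, non uniquely ergodic $C^\infty$ examples exist over every ergodic translation of $\T^d$, for all $d\ge2$.
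\end{obs}

\section{On the smoothness of $f$.}\label{secsmooth}

It remains to prove the two estimates that we postponed, and Proposition \ref{converge}.

\begin{lema}\label{flow}
Let $\psi^t_{c,a}$ denote $g^t_{c,a}$ or $\varphi^t_{c,a}$. Let $c(y)$ be affine and $t(y)$ smooth. Suppose that $1\le1/a\le M$, $|c'|/a\le M$ and $|t^{(i)}|\le\lambda M^i$ for $0\le i\le r$, where $\lambda\le1$. Then the map $(x,y)\mapsto(\psi^{t(y)}_{c(y),a}(x),y)$ is $C_r\lambda M^r$-close to the identity in $C^r$.
\end{lema}

\begin{proof}
The displacement is $a\,t(y)\,\Theta\big((x-c(y))/a,\,t(y)\big)$, where $\Theta(x,t)=(\psi^t_{0,1}(x)-x)/t$. The function $\Theta$ is smooth, with bounded derivatives on $\R\times[-1,1]$. The estimate follows from the Leibniz and chain rules.
\end{proof}

\begin{proof}[Proof of Proposition \ref{program}(3)]
The map $H[G,R]H^{-1}$ consists of the conjugates by $H$ of the increments. These have disjoint supports, so it is enough to bound each of them.

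An increment $S_{n+1}^{\pm1}$ lies on a level where $H=\id$. By \eqref{kappa} it is $C_rN_{n+1}^{2r-n}$-close to the identity in $C^r$, for large $n$.

Any other increment has the form $V_{b'}^{\hat t(y)}$, where $\hat t$ is $-t'$, $t'-t$ or $t$. It is supported in the strip $|x-c(y)|\le2a_n$, on which $H$ is given by Definition \ref{station}. By the definition of $V_{b'}$, its conjugate by $H$ is the conjugate by $\Phi$ of
$$(x,y)\mapsto\Big(\varphi_{c(y),a_n}^{10^{-m}\hat t(y)/a_n}(x),\ y\Big).$$
We have $|c'|/a_n\le N_{n+1}$, so Lemma \ref{flow} applies with $M=N_{n+1}^{2n}$ and $\lambda=C_r10^{-m}$. The linear parts of $\Phi$, of the coordinates, and of their inverses are uniformly bounded. By \eqref{power}, the $C^r$ distance to the identity is at most $C_rN_{n+1}^{2nr-n^2}$. For fixed $r$, both bounds are eventually less than $1/N_n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{res}(4)]
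Since $H_n=\id$ on $P$, we only have to bound the map \eqref{drift}. The translation by $v$ preserves $x-\theta y$. So $R_v\Gamma R_v^{-1}$ is given by the formula for $\Gamma$, with $\psi_i(y-\omega)$ in place of $\psi_i(y)$. As $|\omega|/\beta$ is small, either $\psi_2=1$ near both $y$ and $y-\omega$, or $\psi_1=0$ near both. Hence \eqref{drift} acts locally on $x$ as the identity, or as one of
$$g_{c+\theta y,a_n}^{m(\psi_1(y)-\psi_1(y-\omega))},\qquad g_{c+\theta y,b'}^{\psi_2(y-\omega)-\psi_2(y)}.$$
Apply Lemma \ref{flow} with $M=1/\beta\ge N^{n^2}$ and $\lambda=C_rm\eta/\beta$. Since $m\le1/\beta$, the resulting bound is $C_r\eta^{1-(r+2)/n}$. For fixed $r$ it is eventually less than $1/N_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{converge}]
By \eqref{comm}, $f_{n+1}$ is obtained from $f_n$ by composing on the left with the two maps just estimated. For every $r$, their $C^r$ distances to the identity are summable in $n$. So $f_n$ converges in $C^r$ for every $r$. A far enough tail of the infinite composition is $C^1$-close to the identity, hence a diffeomorphism. Therefore the limit $f$ is a diffeomorphism.
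\end{proof}

The Main Theorem now follows from Theorems \ref{teoA} and \ref{teoB}, Lemma \ref{general} and the first paragraph of Section \ref{seclimit}.

\subsection{A real analytic example.}

When $\alpha$ is free, the scheme of \cite{AK} applies, and a single shear can take the place of \eqref{steer}. The notation in this subsection is independent of Section \ref{secconj}.

\begin{proof}[Proof of the Analytic Theorem]
We construct vectors $\alpha_n\in\mathbb Q^2$, vectors $k_n\in\Z^2$ with positive entries and $k_n\cdot\alpha_n\in\Z$, and area preserving diffeomorphisms $H_n$ whose lifts extend to biholomorphisms of $\mathbb C^2$. Put $f_n=H_nR_{\alpha_n}H_n^{-1}$. Start with $\alpha_0=0$, $k_0=(1,1)$, $H_0=\id$ and $r_0=1$.

At step $n\ge1$, let $(e,e')$ be the standard basis of $\R^2$, in its usual order if $n$ is odd and reversed if $n$ is even. Let $q$ be a common denominator of the entries of $\alpha_{n-1}$, and let $\kappa=k_{n-1}\cdot e'$. Choose a finite set $Z_n$ such that $H_{n-1}(Z_n)$ is $1/n$-dense. Choose $0<r_n\le r_{n-1}$ so small that:
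\begin{itemize}
\item $\diam H_{n-1}(\overline B(\zeta,2r_n))<1/n$ for all $\zeta\in Z_n$;
\item the closed $r_n$-neighborhood $X_n$ of $Z_n\cdot e+\frac1q\Z$ in $\R/\Z$ has measure less than $2^{-n-1}$.
\end{itemize}
Take an integer $L\ge2^{n+1}/r_n$ and put $k_n=k_{n-1}+Lq\,e$.

The function $\kappa^{-1}(Lqx-\lfloor Lqx\rfloor)$ has period $1/q$. Cut it off near $X_n$ and near its jumps, and approximate the result uniformly. This gives a real trigonometric polynomial $\phi$ of period $1/q$ such that $|\phi|\le2/\kappa$ everywhere, $|\phi|\le r_n$ on $X_n$, and $\|\kappa\phi(x)-Lqx\|\le2^{-n}$ outside a set of measure $2^{-n}$. Set
$$G_n(z)=z+\phi(z\cdot e)\,e',\qquad H_n=H_{n-1}G_n.$$
Then $G_n$ commutes with $R_{\alpha_{n-1}}$, and
\begin{equation}\label{anchar}
\|k_{n-1}\cdot G_n(z)-k_n\cdot z\|\le2^{-n}\quad\text{outside a set of area }2^{-n}.
\end{equation}

Let $\alpha_n-\alpha_{n-1}$ be a nonzero rational vector orthogonal to $k_n$, of norm less than $2^{-n}$. Then $k_n\cdot\alpha_n\in\Z$. Take it so small that the lifts of $f_n^{\pm1}$ and $f_{n-1}^{\pm1}$ are $2^{-n}$-close on the ball of radius $n$ in $\mathbb C^2$. Enumerate the rational affine lines of $\R^2$. Whenever $\alpha_n$ misses one of the first $n$ lines, take all later increments so small that $\alpha=\lim\alpha_n$ misses it too. Three consecutive $\alpha_n$ are never collinear, because $k_n$ and $k_{n+1}$ are not parallel. So $\alpha$ is totally irrational. The limit $f=\lim f_n$ is a real analytic, area preserving diffeomorphism isotopic to the identity.

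The map $G_{n+1}$ moves points by at most $2^{-n}r_n$. Hence $H_n^{-1}$ converges uniformly to a semiconjugacy $h$ from $f$ to $R_\alpha$, homotopic to the identity. Put $r_n'=\sum_{i\ge n}2^{-i}r_i\le r_n$. The fiber $h^{-1}(z)$ is the decreasing intersection of the sets $H_n(\overline B(z,r_n'))$, so it is connected. For $\zeta\in Z_n$ we have
$$h^{-1}(\zeta)\subset H_n(\overline B(\zeta,r_n))\subset H_{n-1}(\overline B(\zeta,2r_n)).$$
So for each $\delta>0$ the open set $\{p:\diam h^{-1}(h(p))<\delta\}$ is dense. By Baire's theorem, the injectivity points are dense.

Finally, the function $w_n=\exp(2\pi i\,k_n\cdot H_n^{-1})$ is $f_n$-invariant and uniformly distributed on the unit circle. By \eqref{anchar}, $w_n$ converges in $L^1(\Leb)$. The limit is also uniformly distributed, and it is $f$-invariant because the $f_n$ preserve area and converge uniformly. Thus $\Leb$ has uncountably many ergodic components. Lemma \ref{general} gives the remaining properties.
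\end{proof}

\end{document}
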